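\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\ch}{char}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[Unobstructed Galois extensions]{Galois extensions over which all embedding problems with abelian kernel of given exponent are solvable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be any field, $m$ a positive integer, and $G$ a finite quotient of an iterated semidirect product of groups $\Z_p$, for instance a product of metacyclic groups. We construct a regular $G$-extension of $k(t)$ over which every embedding problem with abelian kernel of exponent $m$ is solvable, whether or not it splits. In particular every finite abelian-by-metacyclic group is a regular Galois group over every field. The same method realizes every supersolvable group with metabelian Sylow subgroups, and solves a family of split embedding problems with nonabelian kernel over all Hilbertian fields.
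\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A finite group $E$ is \emph{regular} over a field $k$ if there is a Galois extension $L/k(t)$ with group $E$ such that $L/k$ is regular. A group that is regular over every field occurs infinitely often as a Galois group over every Hilbertian field. The natural way to realize a solvable group is to build it in abelian layers. Given $K/F$ with group $G$ and an extension
\begin{equation}\label{eq:ext}
1\longrightarrow A\longrightarrow E\longrightarrow G\longrightarrow 1,
\end{equation}
the associated embedding problem asks for a lift of $G_F\to G$ to $E$, where $G_F$ is the absolute Galois group. A lift is called a weak solution, and a surjective lift is called a solution.

When $G\simeq\Z/p^n\Z$ and $A$ is elementary $p$-abelian, Schultz \cite{Sch} decides and counts the solutions over every field, building on Waterhouse \cite{Wa} and on the Galois modules computed in \cite{MSS1,MSS2}. One lesson of that work is that Hilbert's Theorem 90 forces a solution to one embedding problem to bring along solutions to much larger ones. In this paper we exploit that phenomenon for noncyclic $G$ and arbitrary abelian $A$.

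For split problems the situation is classical. If $A$ is abelian and $F$ is Hilbertian, they are solvable by a theorem of Ikeda \cite{Ik}, and even regularly so. This makes all \emph{semiabelian} groups regular over every field; these are the quotients of iterated semidirect products with abelian kernels \cite[Ch.~IV, \S2]{MM}. They include the nilpotent groups of class $2$, by an observation of Thompson, and the groups of order $p^4$, but they already omit some groups of order $64$ \cite{De}. Every finite group is regular over every large field \cite{Po}, but over a number field the regularity of solvable groups is open in general (see, for example, \cite{Le}). The difficulty is the obstruction in $H^2(F,A)$ attached to a nonsplit extension \eqref{eq:ext}.

We show that for the following groups $G$ the extension $K/F$ can be chosen so that all these obstructions vanish at once. Call a finite group a \emph{tower group} if it is a quotient of a profinite group
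\[
\Z_{p_r}\rtimes\bigl(\Z_{p_{r-1}}\rtimes(\cdots\rtimes\Z_{p_1})\bigr),
\]
with arbitrary primes $p_i$ and arbitrary continuous actions. Abelian groups, metacyclic groups, extraspecial $2$-groups and all their direct products are tower groups. Our main result is the following.

\begin{theorem}\label{th:main}
Let $k$ be a field, $G$ a tower group and $m\geq 1$. There is a $G$-extension $K/k(t)$, regular over $k$, such that every embedding problem over $K/k(t)$ whose kernel is a finite abelian group of exponent dividing $m$ has a solution.
\end{theorem}

We prove this together with a realization result.

\begin{theorem}\label{th:regular}
Suppose that a finite group $E$ has an abelian normal subgroup $A$ such that $E/A$ is a tower group. Then $E$ is regular over every field. In particular this holds for every abelian-by-metacyclic group.
\end{theorem}

The simplest case is that of metabelian groups. The theorem also covers groups of derived length three in which every abelian normal subgroup lies in the Frattini subgroup (Example \ref{ex:new}).

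The construction can be started from a given extension instead of the trivial one. This yields cases of the conjecture of D\`ebes and Deschamps \cite{DD} that all finite split embedding problems are regularly solvable. We write $N'$ for the commutator subgroup of $N$.

\begin{theorem}\label{th:split}
Let $K/k$ be a finite Galois extension whose group $H$ acts on a finite metabelian group $N$, and suppose that $N/N'$ is generated by $H$-stable cyclic subgroups. Assume that either
\begin{enumerate}
\item $|H|$ and $|N|$ are relatively prime, or
\item $G_k$ has cohomological dimension at most $1$.
\end{enumerate}
Then for some $n$ the embedding problem $N\rtimes H\to H$ over $k(t_1,\dots,t_n)$ has a solution whose field is regular over $K$. If $k$ is Hilbertian, the problem has a solution over $K/k$.
\end{theorem}

\begin{theorem}\label{th:supersolvable}
Every finite supersolvable group with metabelian Sylow subgroups is regular over every field. In particular this holds for every supersolvable group whose order is not divisible by the sixth power of a prime.
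\end{theorem}

These results fall short of the natural goal, the regularity of all solvable groups. Our method does not reach all nilpotent groups of class $4$; the last section says where it stops.

The proof combines two known ideas. The first goes back to Scholz and Reichardt (see \cite[Ch.~2]{Se}): new ramification should be placed at primes that split in everything built so far. For us this means adjoining a root of a generic norm. That alone kills only a multiple of each obstruction. The second idea is that Hilbert 90 allows one to divide such a relation when the coefficients are a permutation module tensored with roots of unity. This is the mechanism behind the negligible classes of Merkurjev and Scavia \cite{MS}. What we add is an induction in which the solvability of \emph{all} problems at one stage is exactly what is needed to lift the obstructions at the next stage to such coefficients.

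The paper is arranged as follows. Section \ref{sec:notation} fixes notation and describes the cohomology of a group $\Z_p\rtimes\Gamma$. Section \ref{sec:groups} discusses tower groups, and section \ref{sec:norms} constructs the generic norms. The inductive step is in section \ref{sec:step}, and the theorems above are deduced in section \ref{sec:applications}.

\section{Notation and the cohomology of $\Z_p\rtimes\Gamma$}\label{sec:notation}

Homomorphisms, actions and cochains are continuous, and $p,q$ denote primes. A \emph{$p$-module} is a finite discrete module of $p$-power order. We write $F_s$ for a separable closure of $F$, and $\theta_p:G_F\to\Z_p^\times$ for the cyclotomic character when $p\ne\ch F$. If $F'/F$ is a regular extension, then $G_{F'}\to G_F$ is surjective with kernel $G_{F'F_s}$.

Besides basic Galois cohomology \cite{NSW} we use the following published facts.
\begin{enumerate}
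\item[(F1)] If $\ch F=p$, then $H^2(F,M)=0$ for every $p$-module $M$ \cite[Ch.~VI]{NSW}.
\item[(F2)] For a field $F$ and a finite $G_F$-module $A$, there are a finitely generated purely transcendental extension $F'/F$ and a cocycle $u:G_{F'}\to A$ with $u(G_{F'F_s})=A$. If $F$ is Hilbertian, every finite split embedding problem with abelian kernel over $F$ has a solution \cite[\S16.4]{FJ}.
\item[(F3)] If $k(t_1,\dots,t_n)$ has a Galois extension with finite group $E$ which is regular over $k$, then so does $k(t)$ \cite[\S16.2]{FJ}.
\item[(F4)] The Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $\{2,\infty\}$ has the pro-$2$ presentation $\langle s,c\mid c^2=1\rangle$ (\cite{Ma}; see also \cite[Ch.~11]{Ko}).
\end{enumerate}

For the rest of this section $\Gamma$ is a profinite group acting on $T\simeq\Z_p$, and $M$ is a $p$-module for $T\rtimes\Gamma$. Let $M^\flat$ be the group of cocycles $T\to M$. It is a $\Gamma$-module under $(\gamma z)(t)=\gamma z(\gamma^{-1}t\gamma)$, and
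\[
d:M\to M^\flat,\qquad (dm)(t)=tm-m,
\]
is $\Gamma$-equivariant. Since $T$ is a free pro-$p$ group, evaluation at a generator of $T$ is a bijection $M^\flat\to M$. It commutes with every element of $\Gamma$ that centralizes $T$. In particular $M\mapsto M^\flat$ is an exact functor.

Let $\beta_0:T\rtimes\Gamma\to T$ be the cocycle $\beta_0(t\gamma)=t$. Two-term complexes are placed in degrees $0$ and $1$.

\begin{lemma}\label{le:complex}
There are isomorphisms $H^i(T\rtimes\Gamma,M)\simeq\HH^i(\Gamma,[M\to M^\flat])$, and they give an exact sequence
\[
H^1(\Gamma,M^\flat)\xrightarrow{\ \delta\ }H^2(T\rtimes\Gamma,M)\xrightarrow{\ \mathrm{res}\ }H^2(\Gamma,M).
\]
These maps are natural in $M$, in $\Gamma$, and under restriction from $T$ to $p^aT$. If $T$ acts trivially on $M$, then $M^\flat=\Hom(T,M)$ and $\delta(\alpha)=\pm\beta_0\cup\alpha$.
\end{lemma}

\begin{proof}
Identify $T$ with the coset space $(T\rtimes\Gamma)/\Gamma$. Let $I$ be the module of continuous functions $T\to M$, with $(gf)(x)=gf(g^{-1}x)$. Embed $M$ in $I$ as the constant functions and put $Q=I/M$.

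As a $T$-module $I$ is coinduced. So for $j\geq1$ we have $H^j(T,I)=0$ and $H^j(T,Q)=H^{j+1}(T,M)=0$. Hence inflation is an isomorphism
\[
\HH^i(\Gamma,[I^T\to Q^T])\simeq\HH^i(T\rtimes\Gamma,[I\to Q])=H^i(T\rtimes\Gamma,M).
\]
The maps $f\mapsto f(1)$ and $f\mapsto f-f(1)$ identify $I^T$ with $M$ and $Q^T$ with $M^\flat$, and they identify $I^T\to Q^T$ with $d$. By Shapiro's lemma, projection to the term of degree $0$ induces restriction to $\Gamma$. This gives the exact sequence, and naturality is clear from the construction.

Up to sign, $\delta$ is inflation followed by the connecting map of $0\to M\to I\to Q\to0$. Suppose that $T$ acts trivially. View a cocycle $\gamma\mapsto\alpha_\gamma\in\Hom(T,M)$ as a cochain of $T\rtimes\Gamma$ with values in $I$. Its coboundary at $(t\gamma,t'\gamma')$ is the constant function $-(\gamma\alpha_{\gamma'})(t)$, which is the value of $-\beta_0\cup\alpha$.
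\end{proof}

The next lemma says that the obstruction to lifting a class on $T\rtimes\Gamma$ to a larger module, with trivial restriction to $\Gamma$, is a single class of degree two on $\Gamma$.

\begin{lemma}\label{le:lift}
Let $\pi:P\to M$ be a surjection of $p$-modules for $T\rtimes\Gamma$, and let
\[
\widetilde M=\{(m,z)\in M\times P^\flat: dm=\pi z\}.
\]
There is an exact sequence, natural in $\Gamma$,
\[
H^1(\Gamma,P^\flat)\xrightarrow{\ \pi_*\delta\ }H^2(T\rtimes\Gamma,M)\xrightarrow{\ o\ }H^2(\Gamma,\widetilde M).
\]
\end{lemma}

\begin{proof}
The map $P^\flat\to M^\flat$ is surjective. Therefore $[\widetilde M\to P^\flat]\to[M\to M^\flat]$ induces isomorphisms on kernels and cokernels. By Lemma \ref{le:complex} we get $H^2(T\rtimes\Gamma,M)\simeq\HH^2(\Gamma,[\widetilde M\to P^\flat])$. The stated sequence is part of the long exact sequence of this complex.
\end{proof}

\section{Tower groups}\label{sec:groups}

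\begin{definition}
A profinite group $\cG$ is a \emph{tower over} $\cG_0$ if there are groups $\cG_0,\cG_1,\dots,\cG_r=\cG$ with $\cG_i=T_i\rtimes\cG_{i-1}$ and $T_i\simeq\Z_{p_i}$. Thus a tower group is a finite quotient of a tower over the trivial group.
\end{definition}

Quotients and direct products of tower groups are clearly tower groups.

\begin{proposition}\label{prop:towers}
Suppose that a finite group $G$ is generated by an abelian subgroup $B$ together with cyclic normal subgroups $C_1,\dots,C_r$ that commute with one another. Then $G$ is a tower group.
\end{proposition}

\begin{proof}
We may assume that $C_i$ has order a power of a prime $p_i$. Choose a surjection $\mathcal B=\prod_j\Z_{q_j}\to B$ with finitely many factors. The surjection $\Z_{p_i}^\times\to\operatorname{Aut}(C_i)$ of abelian groups is surjective on pro-$q$ parts for every $q$. So the action of $\mathcal B$ on $C_i$ lifts to an action on $T_i=\Z_{p_i}$. Then $G$ is a quotient of $(T_1\times\cdots\times T_r)\rtimes\mathcal B$, which is a tower.
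\end{proof}

This applies to abelian groups and to all metacyclic groups, split or not. It follows that extraspecial $2$-groups are tower groups, since they are central products of dihedral and quaternion groups.

\begin{example}\label{ex:new}
Let $p$ be odd and let $G$ be a nonabelian metacyclic $p$-group. Write $G=\Phi/R$ with $\Phi$ free of rank two, and put
\[
E=\Phi/R'R^p,\qquad A=R/R'R^p.
\]
Theorem \ref{th:regular} applies to $E$. We check that $E$ is neither metabelian nor semiabelian.

Let $1\neq x\in G$. The preimage of $\langle x\rangle$ in $\Phi$ is free of rank at least two, and it has a basis in which all but one element lie in $R$. The resulting Schreier basis of $R$ shows that $A$ has a nonzero free $\F_p[\langle x\rangle]$-summand. Since $x$ has order at least $3$, we get $(x-1)^2A\neq0$. So if $e\in E\setminus A$, then $e$ does not centralize $[A,e]$, and the normal closure of $e$ is nonabelian.

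Hence every abelian normal subgroup of $E$ lies in $A$. In particular $E'$ is nonabelian. Moreover $A$ lies in the Frattini subgroup, because $E$ is a two-generator $p$-group and $G$ is not cyclic. A nontrivial semiabelian group has an abelian normal subgroup with a proper supplement, so $E$ is not semiabelian.
\end{example}

\section{Generic norms}\label{sec:norms}

We begin with the form of Hilbert 90 that we need (compare \cite{MS}).

\begin{lemma}\label{le:h90}
Let $p\neq\ch F$, let $X$ be a finite $G_F$-set, and put $P_j=\mu_{p^j}\otimes\Z[X]$. A class in $H^2(F,P_{n+b})$ that is killed by $p^b$ maps to zero in $H^2(F,P_n)$ under the $p^b$th power map $\mu_{p^{n+b}}\to\mu_{p^n}$.
\end{lemma}

\begin{proof}
By Shapiro's lemma and Hilbert 90, $H^2(F,P_j)=\bigoplus_x\Br(F_x)[p^j]$. Here $x$ runs over representatives of the orbits of $X$, and $F_x$ is the fixed field of the stabilizer of $x$. So the inclusion $P_n\to P_{n+b}$ is injective on $H^2$. The composite $P_{n+b}\to P_n\to P_{n+b}$ is multiplication by $p^b$.
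\end{proof}

Call an extension $F'/F$ \emph{locally rational} if every finite subset of $F'$ lies in a finitely generated purely transcendental subextension. Such an extension is regular, and a locally rational extension of a locally rational extension is locally rational.

\begin{proposition}\label{prop:norms}
Let $G_F$ act on $T\simeq\Z_p$. There are a locally rational extension $F'/F$ and a homomorphism $\phi:G_{F'}\to T\rtimes G_F$, lifting $G_{F'}\to G_F$, with the following properties.
\begin{enumerate}
\item $\phi(G_{F'F_s})=T$.
\item Let $P$ be a $p$-module for $T\rtimes G_F$ on which $p^aT$ acts trivially. If $\eta\in H^2(T\rtimes G_F,P)$ restricts to zero on $G_F$, then $p^{2a}\phi^*\eta=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Giving $\phi$ is the same as giving the cocycle $\beta=\beta_0\circ\phi:G_{F'}\to T$. On $G_{F'F_s}$ this cocycle is a homomorphism, so (1) holds as soon as it is nonzero there modulo $p$.

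Suppose first that $p=\ch F$. Apply (F2) to $T/pT$, and lift the resulting cocycle successively to each $T/p^jT$ using (F1). This gives (1), and (2) follows from (F1). From now on $p\neq\ch F$.

\emph{The field.} For a finite Galois extension $\Omega/F$, let $F_\Omega$ be the function field of the affine space $R_{\Omega/F}\mathbb A^1$, and let $x_\Omega\in\Omega F_\Omega$ be its generic point. The conjugates $gx_\Omega$, for $g\in\Gal(\Omega/F)$, are independent variables that generate $F_sF_\Omega$ over $F_s$. For $\Omega\subseteq\Omega'$ the norm morphism is given in these coordinates by
\begin{equation}\label{eq:norm}
gx_\Omega=\prod_{g'|_\Omega=g}g'x_{\Omega'}.
\end{equation}
It is dominant, so it defines an embedding $F_\Omega\subseteq F_{\Omega'}$ under which $x_\Omega$ is the norm of $x_{\Omega'}$. These embeddings are compatible. Let $F'$ be the union of all the $F_\Omega$; it is locally rational over $F$.

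\emph{The cocycle.} Fix an isomorphism of groups $\varprojlim\mu_{p^j}\to T$, and let $e_j:\mu_{p^j}\to T/p^jT$ be its reductions. When $\Omega$ is large enough, $e_j$ is $G_\Omega$-equivariant. For such $\Omega$ let $(x_\Omega)\in H^1(\Omega F',\mu_{p^j})$ be the Kummer class, and define
\begin{equation}\label{eq:beta}
\beta_j=\cores_{\Omega F'/F'}\bigl(e_{j*}(x_\Omega)\bigr)\in H^1(F',T/p^jT)\qquad(j\geq1).
\end{equation}
Corestriction of Kummer classes is the norm, so $\beta_j$ does not depend on $\Omega$. It follows that $\beta_{j+1}$ reduces to $\beta_j$. After adjusting by coboundaries we may choose compatible representatives, and these define a cocycle $\beta:G_{F'}\to T$.

\emph{Property (1).} Take $\Omega$ as in \eqref{eq:beta} for $j=1$. An element $g\in\Gal(\Omega/F)$ carries $e_1$ to $u_ge_1$ for some integer $u_g$ prime to $p$. The restriction of $\beta_1$ to $G_{F'F_s}$ is therefore the image under $e_1$ of the Kummer class of
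\[
y=\prod_g(gx_\Omega)^{u_g}.
\]
By \eqref{eq:norm}, for every $\Omega'\supseteq\Omega$ the element $y$ is a monomial in the variables $g'x_{\Omega'}$ with exponents prime to $p$. So $y$ is not a $p$th power in any $F_sF_{\Omega'}$, nor in their union $F_sF'$. This proves (1). In particular $\phi$ is surjective.

\emph{Property (2) when $a=0$.} By Lemma \ref{le:complex}, $\eta=\beta_0\cup\alpha$ for some $\alpha\in H^1(F,\Hom(T,P))$. Choose $j\geq1$ with $p^jP=0$, and choose $\Omega$ so large that \eqref{eq:beta} holds and $\alpha$ vanishes over $\Omega$. The projection formula gives
\[
\phi^*\eta=\beta_j\cup\alpha_{F'}=\cores_{\Omega F'/F'}\bigl(e_{j*}(x_\Omega)\cup\alpha_{\Omega F'}\bigr)=0.
\]

\emph{Property (2) in general.} Let $U=p^aT\rtimes G_F$. Let $P^\circ$ be the group $P$ with the same action of $G_F$ and the trivial action of $T$. Then $P=P^\circ$ as $U$-modules. By Lemma \ref{le:complex}, $\eta|_U=\delta(\alpha)$ for some $\alpha\in H^1(F,\Hom(p^aT,P^\circ))$. The restriction map
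\[
\Hom(T,P^\circ)\to\Hom(p^aT,P^\circ)
\]
is $p^a$ times an isomorphism of $G_F$-modules. Hence $p^a\eta|_U=\eta^\circ|_U$ for a class $\eta^\circ\in H^2(T\rtimes G_F,P^\circ)$ in the image of $\delta$. By the previous case $\phi^*\eta^\circ=0$. Thus $p^a\phi^*\eta$ vanishes on $\phi^{-1}(U)$. This subgroup has index $p^a$, so corestriction gives $p^{2a}\phi^*\eta=0$.
\end{proof}

The exponent $2a$ depends only on the action of $T$ and not on the exponent of $P$. This is what allows us to combine the proposition with Lemma \ref{le:h90}.

\section{Solving all embedding problems at once}\label{sec:step}

Since we do not assume any roots of unity, the cyclotomic character has to be carried along. Write $C=\{\pm1\}\subset\Z_p^\times$.

\begin{definition}
Let $p\neq\ch F$. A homomorphism $\rho:G_F\to\cG$ is \emph{$p$-unobstructed} if, for every $p$-module $M$ for $\cG\times\Z_p^\times$, the map
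\[
(\rho,\theta_p)^*:H^2(\cG\times\Z_p^\times,M)\to H^2(F,M)
\]
kills every class whose restriction to $C$ is zero.
\end{definition}

The condition on $C$ is empty for odd $p$. For $p=2$ it accounts for complex conjugation.

\begin{lemma}\label{le:coprime}
Let $\rho:G_F\to\cG$ be a homomorphism, let $p\neq\ch F$, and let $\mathcal N$ be a closed normal subgroup of $\cG$ of order prime to $p$. If $G_F\to\cG/\mathcal N$ is $p$-unobstructed, so is $\rho$.
\end{lemma}

\begin{proof}
The submodule $M^{\mathcal N}$ is a direct summand of $M$, and inflation
\[
H^2(\cG/\mathcal N\times\Z_p^\times,M^{\mathcal N})\to H^2(\cG\times\Z_p^\times,M)
\]
is bijective. So a class that vanishes on $C$ is inflated from a class that vanishes on $C$.
\end{proof}

\begin{lemma}\label{le:start}
Let $p\neq\ch F$. Every homomorphism from $G_F$ to a finite group of order prime to $p$ is $p$-unobstructed.
\end{lemma}

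\begin{proof}
By Lemma \ref{le:coprime} we may assume that the group is trivial. We may then also assume that $F$ is a prime field. If $p$ is odd, then $H^2(\Z_p^\times,M)=0$. If $F$ is finite, then $H^2(F,M)=0$.

This leaves $p=2$ and $F=\Q$. The character $\theta_2$ factors through the group $\langle s,c\mid c^2=1\rangle$ of (F4). It is surjective and $\Z_2^\times$ is not procyclic, so $\theta_2(c)=-1$. A class in $H^2(\Z_2^\times,M)$ that vanishes on $C$ corresponds to a pro-$2$ extension of $\Z_2^\times$ in which $-1$ lifts to an involution. Send $c$ to this involution and $s$ to any lift of $\theta_2(s)$. This lifts $\theta_2$, so the class vanishes over $\Q$.
\end{proof}

We can now prove the inductive step.

\begin{theorem}\label{th:step}
Let $\rho:G_F\to\cG$ be a homomorphism, and let $\cG$ act on $T\simeq\Z_q$. There are a locally rational extension $F'/F$ and a homomorphism $\rho_1:G_{F'}\to T\rtimes\cG$ lifting $\rho$ such that
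\begin{enumerate}
\item $\rho_1(G_{F'F_s})=T$, and
\item for every $p\neq\ch F$, if $\rho$ is $p$-unobstructed then so is $\rho_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $G_F$ act on $T$ through $\rho$. Take $F'$ and $\phi$ from Proposition \ref{prop:norms}, and put $\rho_1=(\mathrm{id}\rtimes\rho)\circ\phi$. Then (1) holds, and for $p\neq q$ statement (2) follows from Lemma \ref{le:coprime}.

Now let $p=q$, and assume that $\rho$ is $p$-unobstructed. Put
\[
\Gamma=\cG\times\Z_p^\times,\qquad r=(\rho,\theta_p):G_F\to\Gamma,
\]
with $\Gamma$ acting on $T$ through $\cG$. Then $(T\rtimes\cG)\times\Z_p^\times=T\rtimes\Gamma$ and $(\rho_1,\theta_p)=(\mathrm{id}\rtimes r)\circ\phi$. Let $M$ be a $p$-module for $T\rtimes\Gamma$, and let $\xi\in H^2(T\rtimes\Gamma,M)$ vanish on $C$. We must show that $\xi$ vanishes over $F'$.

We first cover $M$ by a module to which Lemma \ref{le:h90} applies. Write $\Z/p^j(1)$ for $\Z/p^j\Z$ with $T\rtimes\Gamma$ acting through the factor $\Z_p^\times$. Choose $n$ with $p^nM=0$, and regard
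\[
X=\Hom(\Z/p^n(1),M)
\]
as a finite set with an action of $T\rtimes\Gamma$. Choose $a$ so that $p^aT$ acts trivially on $X$. Put $P_j=\Z/p^j(1)\otimes\Z[X]$ and $P=P_{n+2a}$. Reduction followed by evaluation $1\otimes[x]\mapsto x(1)$ gives an equivariant surjection
\[
\pi:P\longrightarrow P_n\longrightarrow M.
\]
Let $o(\xi)\in H^2(\Gamma,\widetilde M)$ be the class given by Lemma \ref{le:lift}.

We claim that $o(\xi)$ vanishes on $C$. Apply Lemma \ref{le:complex} with $C$ in place of $\Gamma$. It shows that $\xi|_{T\times C}$ lies in $\delta H^1(C,M^\flat)$. By Lemma \ref{le:lift} for $C$, it is then enough to see that $H^1(C,P^\flat)\to H^1(C,M^\flat)$ is surjective. As $C$ centralizes $T$, this map is identified with $H^1(C,P)\to H^1(C,M)$.

Let $c$ generate $C$. A cocycle with values in $M$ is an element $m$ with $cm=-m$. Since $c$ acts by $-1$ on $\Z/p^j(1)$, the element $x\in X$ with $x(1)=m$ is fixed by $c$. Hence $1\otimes[x]\in P$ is negated by $c$, and it lifts $m$. This proves the claim.

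Because $\rho$ is $p$-unobstructed, we conclude that $r^*o(\xi)=0$. Now apply Lemma \ref{le:lift} with $G_F$ in place of $\Gamma$. It gives
\[
(\mathrm{id}\rtimes r)^*\xi=\pi_*\eta
\]
for a class $\eta\in H^2(T\rtimes G_F,P)$ in the image of $\delta$. Such a class restricts to zero on $G_F$, and $p^aT$ acts trivially on $P$. So Proposition \ref{prop:norms} gives $p^{2a}\phi^*\eta=0$.

As a $G_{F'}$-module, $P_j$ is $\mu_{p^j}\otimes\Z[X]$. Lemma \ref{le:h90} with $b=2a$ shows that $\phi^*\eta$ maps to zero in $H^2(F',P_n)$. Since $\pi$ factors through $P_n$, we obtain $(\rho_1,\theta_p)^*\xi=\pi_*\phi^*\eta=0$.
\end{proof}

\section{Realizations over a given field}\label{sec:applications}

All the results of the introduction come from the following statement.

\begin{proposition}\label{prop:general}
Let $\rho_0:G_k\to\cG_0$ be a homomorphism and let $\cG$ be a tower over $\cG_0$. Let $E$ be a finite group with an abelian normal subgroup $A$, and let $h:\cG\to E/A$ be a surjection. Define $N\supseteq A$ by $N/A=h(\ker(\cG\to\cG_0))$, and let $h_0:\cG_0\to E/N$ be the induced map.

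Suppose that $\rho_0$ is $p$-unobstructed for every prime $p\neq\ch k$ dividing $|A|$. Then there are a field $F_1=k(t_1,\dots,t_n)$ and a homomorphism $\lambda:G_{F_1}\to E$ that lifts $h_0\rho_0$ and satisfies $\lambda(G_{F_1k_s})=N$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{th:step} once for each step of the tower. We obtain a locally rational extension $F/k$ and a lift $\rho:G_F\to\cG$ of $\rho_0$. It maps $G_{Fk_s}$ onto $\ker(\cG\to\cG_0)$, and it is $p$-unobstructed for the primes in question.

Consider the $p$-primary part of the class of $E$ in $H^2(E/A,A)$. Its pullback to $\cG\times\Z_p^\times$ comes from $\cG$, so it vanishes on $C$. It therefore vanishes over $F$ when $p\neq\ch k$. When $p=\ch k$ it vanishes over $F$ by (F1). Hence $h\rho$ lifts to a homomorphism $\lambda_0:G_F\to E$.

Let $G_F$ act on $A$ by conjugation through $\lambda_0$, and take $F'/F$ and $u$ as in (F2). Then $\lambda(g)=u(g)\lambda_0(g)$ defines a homomorphism $G_{F'}\to E$. It lifts $h\rho$ and maps $G_{F'F_s}$ onto $A$. As $G_{F'k_s}\to G_{Fk_s}$ is surjective, we get $\lambda(G_{F'k_s})=N$.

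Finally, $F'$ is the directed union of its finitely generated purely transcendental subextensions $F_1/k$, so $G_{F'}=\varprojlim G_{F_1}$. For $F_1$ large enough, $\lambda$ comes from a homomorphism $G_{F_1}\to E$ that lifts $h_0\rho_0$. The image of $G_{F_1k_s}$ then lies in $N$. It contains the image of $G_{F'k_s}$, so it equals $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:regular}]
Apply Proposition \ref{prop:general} with $\cG_0=1$; its hypothesis holds by Lemma \ref{le:start}. Here $N=E$, so $\lambda$ cuts out an $E$-extension of $k(t_1,\dots,t_n)$ that is regular over $k$. Now use (F3). The last assertion follows from Proposition \ref{prop:towers}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Write $G=\Phi/R$ with $\Phi$ free of finite rank. The group $E_m=\Phi/R'R^m$ is finite, and it is an extension of $G$ by an abelian group. By Theorem \ref{th:regular} there is an $E_m$-extension $L/k(t)$ that is regular over $k$. Let $K$ be the subfield corresponding to $E_m\to G$.

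Consider an extension \eqref{eq:ext} with $A$ finite abelian of exponent dividing $m$. The map $\Phi\to G$ lifts to $E$. The lift sends $R$ into $A$, so it factors through a homomorphism $f:E_m\to E$ over $G$. Let $E_m$ act on $A$ through $G$. Then $(a,e)\mapsto af(e)$ is a surjection $A\rtimes E_m\to E$ over $G$. The field $k(t)$ is Hilbertian, so by (F2) the split problem $A\rtimes E_m\to E_m$ over $L/k(t)$ has a solution. Composing it with the surjection solves the given problem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:split}]
Choose $H$-stable cyclic subgroups $C_1,\dots,C_r$ that generate $N/N'$, with $C_i$ of order a power of a prime $p_i$.

In case (1), let $\cG_0=H$ and let $\rho_0:G_k\to H$ be the given map. By Lemma \ref{le:start} it is $p$-unobstructed for every $p\neq\ch k$ dividing $|N|$. The character $H\to\operatorname{Aut}(C_i)$ has order prime to $p_i$, so it lifts to $\Z_{p_i}^\times$.

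In case (2), let $\cG_0=G_k$ and let $\rho_0$ be the identity. It is $p$-unobstructed because $H^2(k,M)=0$ for every finite module $M$. The characters $G_k\to\operatorname{Aut}(C_i)$ lift to $\Z_{p_i}^\times$ because $G_k$ is projective.

In either case we get a tower $(\Z_{p_1}\times\cdots\times\Z_{p_r})\rtimes\cG_0$ over $\cG_0$ that maps onto $(N/N')\rtimes H$. Apply Proposition \ref{prop:general} with $E=N\rtimes H$ and $A=N'$. The resulting $\lambda$ is a solution, and the equality $\lambda(G_{F_1k_s})=N$ says that its field is regular over $K$. If $k$ is Hilbertian, specializing $t_1,\dots,t_n$ gives a solution over $K/k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:supersolvable}]
We use induction on the order of the group $E$. Let $p$ be the largest prime dividing $|E|$. Since $E$ is supersolvable, its Sylow $p$-subgroup $S$ is normal, and so $E=S\rtimes H$. By induction there is an $H$-extension $K/k(t)$ that is regular over $k$.

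The chief factors of $E$ have prime order. By Maschke's theorem, the Frattini quotient $V$ of $S$ is therefore a direct sum of one-dimensional $\F_p[H]$-modules. Lift these to $\Z_p[H]$-lattices $T_i$ of rank one. They are projective because $p\nmid|H|$. So $\bigoplus T_i\to V$ lifts to a map $\bigoplus T_i\to S/S'$, which is surjective by Nakayama's lemma. Thus $S/S'$ is generated by $H$-stable cyclic subgroups.

Now apply Theorem \ref{th:split}(1) over the field $k(t)$. It gives an $E$-extension of $k(t,t_1,\dots,t_n)$ that is regular over $K$, and hence over $k$. By (F3), $E$ is regular over $k$. The last assertion holds because groups of order dividing $p^5$ are metabelian.
\end{proof}

\begin{remark*}
The rank of $T$ is where the method stops. Lemma \ref{le:complex} uses $H^2(T,M)=0$, which fails for a lattice of rank two. If the action on such a lattice is diagonal, we can adjoin its two coordinates one after the other. We have no substitute for this when the action is indecomposable. In particular we do not know whether Theorem \ref{th:main} holds over $\Q$ for every nonabelian group $G$ of order $p^3$ and exponent $p$.
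\end{remark*}

\end{document}
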